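\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}

\begin{document}
\title[$SO(N)$ Lattice Gauge Theory at weak coupling]{The large $N$ limit of $SO(N)$ Lattice Gauge Theory at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beyond two dimensions, the 't Hooft limit of lattice gauge theory in infinite volume has been constructed only at strong coupling. This article treats weak coupling. We consider the $SO(N)$ theory with Wilson's action on even tori whose size diverges with $N$ at an arbitrary rate. In every dimension $d\ge5$ and for all large $\beta$, we prove that Wilson loop expectations converge and factorize as $N\to\infty$, and that the limit is a convergent power series in $1/\beta$. In dimension four we construct the corresponding series, bound its coefficients by $C^nn!$, and show that it determines every large $N$ limit point up to an error $e^{-c\beta}$. The proof is a renormalization group argument in operator norm. It needs no large field expansion, because large fields are excluded scale by scale by gluing three half-spaces along a hyperplane.
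\end{abstract}
\maketitle

\section{Introduction}

Wilson's lattice gauge theories \cite{Wil} are Gibbs measures on collections of $N\times N$ matrices, and their basic observables are the traces of products of these matrices along loops. It was observed by 't Hooft \cite{tH74} that, with a suitable scaling of the coupling, only planar diagrams survive in perturbation theory as $N\to\infty$. Two expectations grew out of this. The first is that the normalized loop variables converge to a deterministic limit, the \emph{master field}. The second is that the weak coupling expansion of this limit converges when no ultraviolet or infrared effects intervene, since the number of planar diagrams grows only exponentially \cite{KNN,tH82}.

The rigorous theory of the master field on $\Z^d$ has developed at the opposite end, where the inverse coupling $\beta$ is small. Chatterjee \cite{Cha19} constructed the limit for $SO(N)$ and expressed it as a convergent series in $\beta$. Basu and Ganguly \cite{BG} evaluated this series in the plane and began its study in higher dimensions. There are now versions for other groups \cite{Jaf,Nis}, a dynamical proof \cite{SZZ}, formulas in terms of surfaces \cite{BCS}, and a version for the heat kernel action \cite{Lem}. All of these assume strong coupling; see \cite{Lem} for a recent account. Large $\beta$ is understood for $d=2$, where gauge fixing reduces the model to a single matrix \cite{GW,Wad,HP}.

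For $d\ge3$ and large $\beta$ the natural approximation is a massless Gaussian field. The action is not convex, and the individual terms of a perturbative expansion have infrared divergences which only gauge invariance removes. One must also show that the Gibbs measure is close to the trivial connection on all length scales. Planar diagrams of \emph{massive} theories were summed by 't Hooft \cite{tH83} and Rivasseau \cite{Riv}, with the sum serving as the definition of the limit. For fixed $N$ there is Ba{\l}aban's renormalization group analysis of the ultraviolet problem \cite{Bal84,Bal85,Bal87}, and the leading term of the free energy is known \cite{Cha16}. To our knowledge the existence of the master field at weak coupling has been open for every $d\ge3$.

\noindent\textbf{Contributions of this article:} We prove both expectations for the $SO(N)$ theory with periodic boundary conditions in every dimension $d\ge5$ (Theorem \ref{t:main}). These are the dimensions in which the effective coupling decreases with the length scale. For $d=4$ the same proof controls a number of scales proportional to $\beta$. This gives a weak coupling expansion with factorial bounds, and it shows that the 't Hooft limit exists up to an error $e^{-c\beta}$ (Theorem \ref{t:four}). We do not prove exact convergence for $d=4$.

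\section{Definitions and Main results}

\subsection{Gibbs Measure}
Let $M\ge4$ be even. A configuration on the torus $(\Z/M\Z)^d$ assigns a matrix $U_e\in SO(N)$ to each directed edge, with $U_{e^{-1}}=U_e^{-1}$. For a path $\gamma=e_1\cdots e_n$, its holonomy is $U_\gamma=U_{e_1}\cdots U_{e_n}$. The Gibbs measure has density
\begin{equation}\label{e:gibbs}
Z_{M,N,\beta}^{-1}\exp\Big(N\beta\sum_p\Tr U_p\Big)
\end{equation}
with respect to product Haar measure. The sum is over plaquettes, each taken with one orientation. This is the normalization of \cite{Cha19,BG}. Throughout, $M=M_N$ is an arbitrary sequence of even integers tending to infinity, and $\langle\cdot\rangle_{N,\beta}$ denotes expectation.

\subsection{Wilson Loops}
A loop $\ell$ in $\Z^d$ projects to the torus, and its Wilson loop variable is $W_\ell=\Tr U_\ell$.

\subsection{Main Results}

\begin{thm}\label{t:main}
Let $d\ge5$. There are $\beta_0=\beta_0(d)$ and, for each loop $\ell$, real numbers $b_n(\ell)$ with $|b_n(\ell)|\le C_\ell\beta_0^n$, such that for all $\beta>\beta_0$ and all loops $\ell_1,\dots,\ell_j$,
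\[
\lim_{N\to\infty}\frac{\langle W_{\ell_1}\cdots W_{\ell_j}\rangle_{N,\beta}}{N^j}=\prod_{i=1}^jw(\ell_i,\beta),
\qquad w(\ell,\beta)=\sum_{n=0}^\infty b_n(\ell)\beta^{-n}.
\]
The numbers $b_n(\ell)$ do not depend on the sequence $M_N$.
\end{thm}

The following consequence should be compared with the formulas for the plaquette spectrum and the free energy in \cite{BG}.

\begin{cor}\label{c:main}
Let $d\ge5$ and $\beta,\beta'>\beta_0$. For each loop $\ell$, the empirical spectral measure of $U_\ell$ converges in probability to a deterministic measure. Moreover $N^{-2}M_N^{-d}\log(Z_{M_N,N,\beta}/Z_{M_N,N,\beta'})$ converges to a real analytic function of $\beta$.
\end{cor}

\begin{thm}\label{t:four}
Let $d=4$. There are constants $\beta_0,C,c>0$ and, for each loop $\ell$, real numbers $b_n(\ell)$ with $|b_n(\ell)|\le C_\ell C^nn!$, not depending on $M_N$, such that for all $\beta>\beta_0$ and $n\ge1$,
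\[
\limsup_{N\to\infty}\Big|\frac{\langle W_\ell\rangle_{N,\beta}}N-\sum_{j<n}b_j(\ell)\beta^{-j}\Big|\le C_\ell\,C^nn!\,\beta^{-n}.
\]
For $n=\lceil c\beta\rceil$ the right side is at most $C_\ell e^{-c\beta}$.
\end{thm}

\section{Overview}

\subsection{The method}
We average the configuration over blocks of side $L$, add a little noise, and repeat. This produces block fields $U^{(0)},U^{(1)},\dots$. Covariant averaging, the use of a tree in each block to fix the gauge, and smooth background fields are taken from Ba{\l}aban \cite{Bal84,Bal85,Bal87}; see \cite{Dim} for the abelian case. Fourier formulas like those of Section \ref{s:lin} are familiar from work on perfect actions \cite{BW}. Our argument then has three parts.

First, we work with the gradient of the effective action, which we call the force, and never with the action itself. Given a block field, the field on the previous level is sampled by Hamiltonian dynamics with resampled momenta \cite{HMC}. If the momenta are truncated in operator norm, this dynamics is a holomorphic contraction in operator norm, uniformly in $N$. We use it to \emph{define} a sequence of forces $F_k$ on a fixed ball of small fields. Contracting dynamics were used for convex matrix models in \cite{GS}, and at strong coupling in \cite{SZZ}.

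Second, we show that $F_k$ approximates the true force on level $k$, provided that the plaquette variables on the earlier levels are close to the identity in operator norm.

Third, we show that this last property passes to level $k$. The force is small, so the curvature is almost harmonic, and hence almost constant. It remains to exclude a constant curvature, possibly carried by a subspace of small rank. For this we glue three conditionally independent half-spaces along a hyperplane. Any two of them form a sample of the Gibbs measure, so they carry opposite curvatures. Since three is odd, the curvature must almost vanish.

\subsection{Notation}
From now on $d\ge4$ and $N\ge5$. Let $\g$ and $\g_\C$ be the real and the complex antisymmetric matrices. We write $\|\cdot\|$ for the operator norm, $(X,Y)=\Tr X^TY$, $\tr=N^{-1}\Tr$ and $\pi(X)=(X-X^T)/2$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to one as $N\to\infty$, all other parameters being fixed.

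A \emph{field} is a bounded map $A$ from the directed edges of $\Z^d$ to $\g_\C$ with $A_{e^{-1}}=-A_e$. It is real if it takes values in $\g$. We put $\|A\|=\sup_e\|A_e\|$ and identify a small field with the configuration $U=e^A$. The coboundary operator is $\dd$. A gauge transformation $h$ acts by $U^h_{xy}=h_xU_{xy}h_y^{-1}$. For $h=e^{-\phi}$ this reads $A^h=A+\dd\phi+(\text{higher order terms})$. The gradient $\nabla_ef\in\g$ of a function of $U$ is defined by $(\nabla_ef,Y)=\frac{d}{ds}f(e^{sY}U_e)|_{s=0}$.

Edges and plaquettes are located at their midpoints, and $|x|$ is the maximum norm. Put
\[
\|A\|_{x,n}=\sup_e\,(1+|e-x|/n)^{-4}\|A_e\|,
\]
and likewise for functions on plaquettes. For a linear map $T$, let $|T|_n$ be the least constant such that $\|(TA)_e\|\le|T|_n\|A\|_{e,n}$ for all $e$ and $A$. Then $\|TA\|_{x,n}\le|T|_n\|A\|_{x,n}$ for all $x$. Thus $|\cdot|_n$ is submultiplicative, and it is decreasing in $n$. For a holomorphic map $\Phi$, let $[\Phi]_n$ be the supremum of $|\D\Phi|_n$ over its domain. We omit the index in $|\cdot|_1$ and $[\cdot]_1$. Cauchy estimates apply to all these norms. We fix a smooth even function $\chi$ on $\mathbb R^d$, supported in $\{|x|<1\}$ and equal to one near the origin.

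The proof uses parameters $L,\eta,\rho,\Lambda,c_0$, chosen in this order. The odd integer $L$ and the number $\Lambda$ are large, and the others are small. We set
\[
a=L^{d-4},\qquad r=\rho^{1/2}.
\]
Constants $C,c$ do not depend on these parameters, and $C_L,c_L$ depend only on $L$. The constant in $O(\rho)$ may depend on $L$ and $\eta$, and $C_\rho$ may depend on $L,\eta,\rho$. No constant depends on $N$ or on the level $k$.

\subsection{Organization of the article}
Section \ref{s:lin} introduces the block map and solves the linearized problem. Section \ref{s:force} constructs the forces, and Section \ref{s:limit} shows that they converge as $N\to\infty$. Neither involves the Gibbs measure, which is compared with the construction in Section \ref{s:comp}. Section \ref{s:three} contains the argument with three half-spaces. The main results are deduced in Section \ref{s:proofs}, and Section \ref{s:open} lists some open questions.

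\section{Block Averaging and the Gaussian Flow}\label{s:lin}

\subsection{The block map}
Take two copies of $\Z^d$, called fine and coarse, and place the coarse site $y$ at the fine site $Ly$. When both lattices are present, distances are measured in the fine one. So for maps between coarse fields, $|\cdot|_L$ is the norm $|\cdot|$ of the coarse lattice.

Let $u$ be the sum of six independent uniform points of $\{x\in\Z^d:|x|<L/2\}$, so that $|u|<3L$. Let $\sigma$ be the shortest path from $0$ to $u$ which adjusts the coordinates one at a time, in a uniformly random order. For a directed coarse edge $b=(y,y')$, let $\gamma$ be the random path which follows $Ly+\sigma$, then goes straight to $Ly'+u$, and then follows $Ly'+\sigma$ backwards. Let $\gamma_0$ be the straight path from $Ly$ to $Ly'$. Writing $\mathbf E$ for the average over $\sigma$, define
\[
Q_b(U)=\exp\big(\mathbf E\,\pi(U_\gamma U_{\gamma_0}^{-1})\big)\,U_{\gamma_0}\in SO(N).
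\]
Then $Q_{b^{-1}}=Q_b^{-1}$, and $Q$ commutes with gauge transformations and with the symmetries of the coarse lattice. If $\|U_p-1\|\le\eps$ for all plaquettes within distance $5L$ of $b$, then
\begin{equation}\label{e:Q}
\|U_\gamma-Q_b\|\le C_L\eps,\qquad\|\mathbf EU_\gamma-Q_b\|\le C_L\eps^2.
\end{equation}
Indeed $O=U_\gamma U_{\gamma_0}^{-1}$ is within $C_L\eps$ of the identity, and $\|O-1-\pi(O)\|\le\|O-1\|^2$ for orthogonal $O$.

The linearization of $Q$ is $(qA)_b=\mathbf E\sum_{e\in\gamma}A_e$. We have $q=q_0-\dd\kappa$, where $q_0$ is the contribution of the straight part of $\gamma$, and $(\kappa A)_y=\mathbf E\sum_{e\in Ly+\sigma}A_e$. Also $q\,\dd\phi=\dd(\phi(L\,\cdot))$.

\subsection{The linear problem}
The operators in the next lemma have real scalar kernels, and adjoints refer to $\ell^2$. The symbol of a convolution operator on fields is a $d\times d$ matrix depending on the momentum $\theta$.

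\begin{lem}\label{l:lin}
There are convolution operators $K_k$, $k\ge0$, with $K_0=\dd^*\dd$ and the following properties. All bounds are uniform in $k$ and $L$.
\begin{enumerate}
\item[(i)] $K_k$ is self-adjoint and invariant under lattice symmetries, $K_k\dd=0$, and $K_k\ge c\,\dd^*\dd$. Its kernel decays faster than any power, and its symbol is $\theta^T\theta-\theta\theta^T+O(|\theta|^3)$.
\item[(ii)] There is a map $H=H_k$ from coarse to fine fields, commuting with coarse translations, such that
\begin{equation}\label{e:H}
K_kH=a\,q^*K_{k+1},\qquad qH=1-K_{k+1}.
\end{equation}
For $0\le j\le3$ and every $s$, the $j$-th differences of $H(e,b)$ under unit translations of $e$ are at most $C_sL^{-1-j}(1+|e-b|/L)^{-s}$.
\item[(iii)] If the oriented plaquettes $p,p'$ are translates of each other within distance $10$ of the origin, then for $n\ge1$ and finitely supported $B$,
\[
\|(\dd B)_p-(\dd B)_{p'}\|\le Cn^{-1}\|\dd B\|_{0,n}+C_n\|K_kB\|_{0,n}.
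\]
\end{enumerate}
\end{lem}

\begin{proof}
Index a positively oriented edge by its starting point and direction. On $0$-forms, $\dd$ has symbol $\partial(\theta)=(e^{i\theta_\mu}-1)_\mu$. For odd $n$ put
\[
s_n(\zeta)=\prod_\nu\Big(\frac{\sin(\zeta_\nu/2)}{n\sin(\zeta_\nu/2n)}\Big)^6,\qquad
\Omega_n(\zeta)=s_n(\zeta)\operatorname{diag}\Big(\frac{\partial_\mu(\zeta)}{n\,\partial_\mu(\zeta/n)}\Big).
\]
For $|\zeta|\le\pi n$, each derivative of $\Omega_n$ is bounded by $C\prod_\nu(1+|\zeta_\nu|)^{-6}$. For $|\zeta|\le\pi$, the inverse of $\Omega_n$ is bounded. Both bounds are uniform in $n$. Also $\Omega_L(\zeta)\Omega_n(\zeta/L)=\Omega_{nL}(\zeta)$.

Let $\sum^{(n)}$ denote the sum over $\zeta\in\theta+2\pi\Z^d$ modulo $2\pi n\Z^d$. The operator $q_0$ maps the plane wave $ve^{i\zeta\cdot x/L}$ to $L\Omega_L(\zeta)ve^{i\theta\cdot y}$. Its adjoint maps $ve^{i\theta\cdot y}$ to $L^{1-d}\sum^{(L)}\Omega_L(\zeta)^*ve^{i\zeta\cdot x/L}$. For $\theta\notin2\pi\Z^d$, define positive diagonal matrices by
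\[
\Sigma_0=(\partial^*\partial)^{-1},\qquad
\Sigma_{k+1}(\theta)=1+L^{-2}{\sum}^{(L)}\Omega_L(\zeta)\Sigma_k(\zeta/L)\Omega_L(\zeta)^*.
\]
Let $K_k(\theta)$ be the inverse of the compression of $\Sigma_k(\theta)$ to $\partial(\theta)^\perp$, extended by zero. Thus $K_kv$ is characterized by
\begin{equation}\label{e:char}
K_kv\perp\partial,\qquad\Sigma_kK_kv-v\in\C\partial.
\end{equation}

(i) The algebraic properties follow from the definition. With $n=L^k$, iteration gives
\[
\Sigma_k(\theta)={\sum}^{(n)}\frac{\Omega_n\Omega_n^*(\zeta)}{n^2\,\partial^*\partial(\zeta/n)}
+\sum_{j<k}L^{-2j}{\sum}^{(L^j)}\Omega_{L^j}\Omega_{L^j}^*(\zeta).
\]
Let $|\theta|\le\pi$, $v=n\partial(\theta/n)$ and $\Omega=\Omega_n(\theta)$. Separating the term $\zeta=\theta$ of the first sum, we get $\Sigma_k=\Omega((v^*v)^{-1}+\Xi)\Omega^*$, where $\Xi\ge0$ has uniformly bounded derivatives of each order. Hence the derivatives of $\Sigma_k$ of order $j\ge0$ are $O(|\theta|^{-2-j})$. The case $j=0$ gives $K_k\ge cK_0$. Put $Y=v^*v-vv^*$. Since $\Omega v$ is a multiple of $\partial(\theta)$, \eqref{e:char} gives
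\[
K_k=(\Omega^*)^{-1}Y(1+\Xi Y)^{-1}\Omega^{-1}.
\]
As $\det(1+\Xi Y)\ge1$, this is smooth with uniform bounds, also at $\theta=0$, and it has the stated expansion.

(ii) We first seek a map $H^0$ sending $ve^{i\theta\cdot y}$ to $\sum^{(L)}\hat H(\zeta)ve^{i\zeta\cdot x/L}$. By \eqref{e:char}, $\Sigma_{k+1}K_{k+1}=1+\partial\lambda_1$ for a row vector $\lambda_1(\theta)$ which is smooth off $2\pi\Z^d$. For $|\zeta|\le\pi L$ put
\[
\hat H(\zeta)=L^{-3}\Sigma_k(\zeta/L)\Omega_L(\zeta)^*K_{k+1}(\zeta)-\frac{\chi(\zeta)}{s_L(\zeta)}\,\partial(\zeta/L)\lambda_1(\zeta),
\]
and extend periodically. The range of $\Omega_L^*K_{k+1}$ is orthogonal to $\partial(\zeta/L)$. So $K_kH^0=aq_0^*K_{k+1}=aq^*K_{k+1}$, where the second equality uses $\dd^*K_{k+1}=0$. Further, for $|\theta|\le\pi$,
\begin{equation}\label{e:alias}
L{\sum}^{(L)}\Omega_L(\zeta)\hat H(\zeta)=1-K_{k+1}(\theta)+\partial(\theta)\lambda(\theta),\qquad\lambda=(1-\chi)\lambda_1,
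\end{equation}
and $\lambda$ is smooth. Outside a fixed neighbourhood of $\zeta=0$, the definition shows that each derivative of $\hat H$ is bounded by $CL^{-1}\prod_\nu(1+|\zeta_\nu|)^{-6}$. Near $\zeta=0$ the same bound follows by solving \eqref{e:alias} for $\hat H(\theta)$. The kernel of $H^0$ is $(2\pi)^{-d}\int_{|\zeta|\le\pi L}\hat H(\zeta)e^{i\zeta\cdot(x/L-y)}d\zeta$, and integration by parts gives the stated bounds for it.

By \eqref{e:alias}, $qH^0=1-K_{k+1}+\dd(\lambda-\kappa H^0)$. The kernel of $\lambda-\kappa H^0$ decays rapidly, uniformly in $L$, because $\sigma$ has length at most $3dL$. Let $(I\psi)_x=\sum_y\chi(x/L-y)\psi_y$, so that $q\,\dd I=\dd$. Then $H=H^0-\dd I(\lambda-\kappa H^0)$ has all the required properties.

(iii) By \eqref{e:char}, $\dd B=\chi(n\theta)\,\dd B+(1-\chi(n\theta))\,\dd\Sigma_k\,K_kB$ in terms of multipliers. The kernel of $\chi(n\theta)$ has the form $n^{-d}f(x/n)$ for a fixed Schwartz function $f$, so taking a difference gains $n^{-1}$. The multiplier $(1-\chi(n\theta))\dd\Sigma_k$ is smooth, with bounds depending only on $n$.
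\end{proof}

In particular $|H|_L\le C/L$ and $a^{-1}|H^*|_L\le CL^3$. Also $\dd H\dd=0$, since $K_kH\dd=0$ and $K_k\ge c\,\dd^*\dd$.

\subsection{Gauge fixing in a block}
Fix a spanning tree of the block $\{|x|<L/2\}$, rooted at its centre, and translate it to the blocks around all coarse sites. We call the union the \emph{forest}, and the other fine edges \emph{free}. If $X$ vanishes on the forest, then
\begin{equation}\label{e:forest}
X=T_1\,\dd X+T_2\,qX
\end{equation}
for fixed periodic operators $T_1,T_2$ of finite range. Indeed, for an edge $e$ inside a block, $X_e$ is the sum of $X$ around a loop in that block. For an edge $e$ joining the two blocks of a coarse edge $b$, the difference $X_e-(qX)_b$ is an average of sums of $X$ around loops of length at most $C_L$.

Let $\cL=K_k+aq^*q$, and let $\cL_f$ be its compression to the free edges. By \eqref{e:forest} and Lemma \ref{l:lin}(i), we have $c_L\le\cL_f\le C_L$ on $\ell^2$.

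\section{The Effective Force}\label{s:force}

\subsection{Forces}
A \emph{force} is a holomorphic map $F$ from the ball $\{\|A\|<\rho\}$ to bounded $\g_\C$-valued functions on positively oriented edges, with $[F]<\infty$. We extend it to reversed edges by the rule obeyed by gradients, $F_{e^{-1}}=-U_e^{-1}F_eU_e$. It is \emph{symmetric} if it commutes with all symmetries of $\Z^d$. It is \emph{covariant} if
\[
F(A^h)_{xy}=h_xF(A)_{xy}h_x^{-1},\qquad h=e^{-\phi},
\]
for all sufficiently small real $A$ and $\phi$. By analytic continuation, this identity then holds for complex $(A,\phi)$ along each ray from the origin, as long as $A$ and $A^h$ stay in the ball.

\begin{lem}\label{l:ward}
Let $F$ be symmetric and covariant. Then $F(0)=0$, and $\D F(0)$ has a scalar kernel and annihilates $\dd\phi$. For each $k$ there is a unique $z\in\C$ such that the symbol of $\D F(0)-(1+z)K_k$ is $O(|\theta|^3)$, and $|z|\le C|\D F(0)-K_k|$.
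\end{lem}

\begin{proof}
Since $[F]<\infty$, the operator $\D F(0)$ is given by its kernel. The adjoint representation on $\g_\C$ is irreducible. So covariance under constant $h$ and Schur's lemma show that $F(0)=0$ and that the kernel is scalar. Covariance at $A=0$ gives $\D F(0)\dd\phi=0$.

The kernel of $T=\D F(0)-K_k$ has absolute fourth moment at most $|T|$. Consider its symbol with phases taken at midpoints; the property of being $O(|\theta|^3)$ does not depend on this convention. By symmetry under reflections and permutations, up to $O(|\theta|^3)$ its diagonal entries are $\alpha_0+z\,\theta^T\theta+\alpha_1\theta_\mu^2$ and its other entries are $\alpha_2\theta_\mu\theta_\nu$. It annihilates the vector $(\sin(\theta_\mu/2))_\mu$. This forces $\alpha_0=0$ and $\alpha_1=\alpha_2=-z$. Now use Lemma \ref{l:lin}(i).
\end{proof}

We call $F$ \emph{$k$-admissible} if it is symmetric and covariant, the remainder $R=F-K_k$ satisfies $[R]\le r$, and the symbol of $R_1=\D R(0)$ is $O(|\theta|^3)$. Wilson's force
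\[
F_0(A)_e=-\nabla_e\sum_p\Tr U_p=\sum_{p\text{ starting with }e}\pi(U_p)
\]
is $0$-admissible, with $R_1=0$. The next lemma shows that an admissible remainder is very small on smooth fields. It is the source of contraction.

\begin{lem}\label{l:irr}
If $F$ is $k$-admissible, then $|R_1H|_L\le CL^{-4}|R_1|$, and $[R\circ H]_L\le CL^{-7/2}r+O(\rho)$ on the ball $\|B\|<\rho$.
\end{lem}

\begin{proof}
Fix an edge $e$ starting at $x$, and a coarse field $v$ with $\|v\|_{x,L}\le1$. By Lemma \ref{l:lin}(ii), the field $Hv$ differs from its discrete Taylor polynomial of degree two at $x$ by at most $CL^{-4}(1+s)^3$ at distance $s\le L$, and by at most $CL^{-1}(s/L)^4$ at distance $s>L$. The kernel of $R_1$ annihilates this polynomial. This proves the first bound.

Let $R_2=R-R_1=F-\D F(0)$. We pass to a gauge in which the field vanishes at $x$. Put
\[
\phi_{x'}=-\chi\Big(\frac{x'-x}L\Big)\sum_\mu(x'-x)_\mu\,(HB)_{(x,x+e_\mu)},\qquad H^xB=HB+\dd\phi .
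\]
Then $\|\phi\|\le C\|B\|$ and $\|H^xB\|\le C\|B\|/L$. At distance $s$ from $x$, the field $H^xv$ is bounded by $CL^{-2}(1+s)$ if $s\le L$, and by $CL^{-1}(s/L)^4$ otherwise. Since $\phi_x=0$, covariance gives $F(HB)_e=F(H^xB+\text{higher order terms})_e$. Together with $\D F(0)\dd\phi=0$ and Cauchy's estimate, this shows that the derivative of $R_2(HB)_e-R_2(H^xB)_e$ in the direction $v$ is $O(\rho)$.

It remains to bound $(\D R_2(Y)y)_e$ for $Y=H^xB$ and $y=H^xv$. Write $Y=Y'+Y''$ and $y=y'+y''$, where one prime denotes restriction to distance at most $L^{1/2}$ from $x$. Then
\[
\|y'\|\le CL^{-3/2},\qquad\|y'\|_{x,1}\le CL^{-2},\qquad\|y''\|_{x,1}\le CL^{-7/2},
\]
and the same bounds hold for $Y/\rho$. We have
\[
\D R_2(Y)y=\D R_2(Y)y''+\D R_2(Y')y'+\int_0^1\D^2R(Y'+sY'')(y',Y'')\,ds .
\]
At $e$, the first term is at most $Cr\|y''\|_{x,1}$. By Schwarz's lemma, the second is at most $Cr\rho^{-1}\|Y'\|\,\|y'\|_{x,1}$. By Cauchy's estimate in the direction $y'$, the third is at most $Cr\rho^{-1}\|y'\|\,\|Y''\|_{x,1}$. Each of these is at most $CrL^{-7/2}$.
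\end{proof}

\subsection{The dynamics}
Let $F$ be $k$-admissible. For a fine configuration $U=e^A$ and a coarse configuration $V=e^B$, put
\[
J(U,V)=-\sum_b\Tr\big(V_bQ_b(U)^{-1}\big),\qquad G=F(A)+a\nabla^UJ .
\]
Only the gradients of $J$ are used. They are local power series, and the linear parts of $\nabla^VJ$ and $\nabla^UJ$ are $B-qA$ and $-q^*(B-qA)$. We write
\[
A=HB+X,
\]
where $X$ vanishes on the forest, and we attach momenta $P_e\in\g_\C$ to the positively oriented free edges. We work on the domain $\|B\|<\rho$, $\|X\|,\|P\|\le\rho/4$, and we take $L$ so large that $\|HB\|\le\rho/8$. The symbol $\cN$ denotes any holomorphic map on this domain which vanishes to second order at the origin and has $[\cN]_L=O(\rho)$. By \eqref{e:H},
\begin{equation}\label{e:G}
G=\cL X+R(HB+X)+\cN .
\end{equation}

Let $S_{n,e}\in\g$ be independent Gaussian matrices with density proportional to $e^{-N(S,S)/2}$, each replaced by zero if its norm exceeds $3$. A given matrix is replaced with probability exponentially small in $N$. Fix $\tau=\tau(L)>0$ with $\tau^2\cL_f\le1$. For a complex number $t$ with $|t|<\rho^2$, consider on the free edges, for times in $(-\infty,0]$, the equations
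\begin{equation}\label{e:dyn}
\dot U_e=P_eU_e,\qquad\dot P_e=-G_e\quad\text{on }(n\tau,(n+1)\tau),\qquad P_e(n\tau)=tS_{n,e}.
\end{equation}
Here $U$ is continuous in time, and $P$ is reset at the times $n\tau$.

\begin{lem}\label{l:dyn}
The equations \eqref{e:dyn} have a unique solution with $\|X\|,\|P\|\le\rho/4$ at all times. It is holomorphic in $(B,t)$ and satisfies $\|X\|,\|P\|\le C_Lr\rho$. Its value $X^*$ at time zero, as a function of $B$, satisfies $[X^*]_L\le C_Lr$.
\end{lem}

\begin{proof}
Consider first the linear system
\begin{equation}\label{e:linsys}
\dot X=P+f_1,\qquad\dot P=-\cL_fX+f_2,\qquad P(n\tau)=P_n .
\end{equation}
When $f$ and $P_n$ vanish, $X$ is multiplied by $\cos(\tau\sqrt{\cL_f})$ in each period. This operator commutes with translations by $L\Z^d$. Its symbol is a Hermitian matrix of norm at most $1-c_L$, with derivatives of each order bounded in terms of $L$. A derivative of order $j$ of the $n$-th power of the symbol is therefore at most $C_{L,j}n^j(1-c_L)^n$. Taking $j\le d+5$ gives $|\cos(\tau\sqrt{\cL_f})^n|_L\le C_Le^{-c_Ln}$. By Duhamel's formula, a solution on $[-T,0]$ with $T\in\tau\mathbb N$ satisfies
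\begin{equation}\label{e:duh}
\|(X,P)(s)\|_{x,L}\le C_L\Big(e^{-c_L(s+T)}\|X(-T)\|_{x,L}+\sup_n\|P_n\|_{x,L}+\int_{-T}^se^{-c_L(s-s')}\|f(s')\|_{x,L}\,ds'\Big)
\end{equation}
for every $x$. The same bound follows for the supremum norm. In particular, for bounded data there is a unique bounded solution on $(-\infty,0]$.

By \eqref{e:G}, the system \eqref{e:dyn} is \eqref{e:linsys} with $f_1=\cN$ and $f_2=-R(HB+X)+\cN$. These functions of $(X,P,B)$ vanish at the origin and satisfy $[f]_L\le Cr$. Since $C_Lr$ is small, the Picard iteration is a contraction, and its limit is holomorphic and of size at most $C_L(r\rho+|t|)$. Differentiating in $B$ and applying \eqref{e:duh} gives the last bound.
\end{proof}

\subsection{One step}
The natural candidate for the new force is the expectation of $\nabla^VJ$. We add a term which will have mean zero under the Gibbs measure, and which cancels the linear dependence on $X$.

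Let $\bar H$ be $H$ with its kernel set to zero beyond distance $m_1L$, where $m_1=m_1(L,\eta)$ is so large that $|(H-\bar H)^*|_L\le\eta$. For a coarse edge $b$ and a fine edge $e$, let $T_{be}$ be the following holonomy from the starting point of $b$ to the starting point of $e$. It uses $V$ along a shortest coarse path to the root of the relevant block, and then $U$ along the tree. We choose these paths compatibly with translations. Define
\begin{equation}\label{e:Psidef}
\Psi_b=\nabla^V_bJ+a^{-1}\sum_e\bar H(e,b)\,T_{be}G_eT_{be}^{-1}.
\end{equation}
By \eqref{e:H}, $B-qA=K_{k+1}B-qX$ and $a^{-1}H^*\cL=q$. Hence
\begin{equation}\label{e:Psi}
\Psi(X,B)=K_{k+1}B+a^{-1}H^*R(A)-a^{-1}(H-\bar H)^*\big(\cL X+R(A)\big)+\cN .
\end{equation}
Since $\rho$ is chosen after $\eta$, this implies
\begin{equation}\label{e:PsiX}
|\D_X\Psi|_L\le C_L\eta .
\end{equation}
Let $\tilde F$ be the average of the force $B\mapsto\E\Psi(X^*,B)$ over the lattice symmetries fixing the origin. The noise is symmetric, so $\tilde F$ is a holomorphic function of $t^2$.

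\begin{ppn}\label{p:step}
The force $\tilde F$ is symmetric and covariant. Let $z$ be given by Lemma \ref{l:ward} for $\tilde F$ and $K_{k+1}$. Then $F^+=\tilde F/(1+z)$ is $(k+1)$-admissible, and its remainder satisfies
\[
|R_1^+|+|z|\le\tfrac14|R_1|+C_\rho|t|^2.
\]
\end{ppn}

\begin{proof}
Symmetry is clear. Let the coarse field $B$ and the coarse gauge transformation $h$ be real and very close to trivial. There is a unique extension of $h$ to the fine lattice which transforms $e^{HB}$ into $e^{H(B^h)}$ on the forest. It is real, close to the identity, and independent of the noise. It maps the solution of \eqref{e:dyn} for $B$ to a solution for $B^h$ with conjugated noise, and this is the solution of Lemma \ref{l:dyn} by uniqueness. The conjugated noise has the same law, and \eqref{e:Psidef} is covariant. So $\tilde F$ is covariant.

By Lemma \ref{l:dyn} and Cauchy's estimate, $[R(HB+X^*)-R(HB)]_L\le C_Lr^2=C_L\rho$. Put $\tilde R=\tilde F-K_{k+1}$. From \eqref{e:Psi}, Lemma \ref{l:irr} and $a^{-1}|H^*|_L\le CL^3$ we get
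\[
[\tilde R]\le(CL^{-1/2}+C_L\eta)\,r+O(\rho).
\]
The averaging over symmetries contributes only to the last term, through the conjugation on reversed edges.

Next let $t=0$. Then $X^*=0$ at $B=0$, and the terms $\cN$ do not contribute to derivatives there. So $|\D X^*(0)|_L\le C_L|R_1|$, and the first part of Lemma \ref{l:irr} gives $|\D\tilde R(0)|\le(CL^{-1}+C_L\eta)|R_1|$. For general $t$, Schwarz's lemma in the variable $t^2$ shows that $\D\tilde R(0)$ changes by at most $2\rho^{-4}|t|^2$.

Finally, $|z|\le C|\D\tilde R(0)|$ and $R^+=(\tilde R-zK_{k+1})/(1+z)$. So passing from $\tilde R$ to $R^+$ and $z$ costs a factor $C$ independent of $L$. Choosing $L$, then $\eta$, then $\rho$ completes the proof.
\end{proof}

\subsection{The flow}
Let $g\in\C$; eventually $g=1/\beta$. Put $\bar g_k=|g|$ if $d=4$, and $\bar g_k=2^{-k}|g|$ if $d\ge5$. We call the level $k$ \emph{allowed} if
\[
\bar g_0+\dots+\bar g_k<c_0 .
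\]
For $d\ge5$ and $|g|<c_0/2$, all levels are allowed. Start with $F_0$ and $g_0=g$. Apply Proposition \ref{p:step} to $F_k$ with $t^2=g_k$, call the results $F_{k+1}$ and $z_k$, and set
\[
g_{k+1}=\frac{g_k}{a(1+z_k)} .
\]
Let $C_\rho$ be the constant of that proposition. On all allowed levels, induction gives
\begin{equation}\label{e:flow}
|g_k|\le2\bar g_k,\qquad|\D F_k(0)-K_k|\le8C_\rho\bar g_k,\qquad|z_k|\le4C_\rho\bar g_k .
\end{equation}
Indeed, the first two bounds on level $k$ imply the third, and they imply the second on level $k+1$. The first on level $k+1$ holds because $\prod_{j\le k}(1-|z_j|)\ge1/2$ when $c_0$ is small. Everything is holomorphic in $g$. If $g>0$, then $g_k>0$ and $F_k$ maps real fields to $\g$.

Observables are transported by the same dynamics. Given loops $\ell_1,\dots,\ell_j$, put
\[
\cO_0(A)=\prod_i\tr U_{\ell_i},\qquad\cO_{k+1}(B)=\E\,\cO_k(HB+X^*).
\]
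Let $[\cO]$ be the least constant with $|\D\cO(A)v|\le[\cO]\,\|v\|_{0,1}$ on the ball. Then $[\cO_{k+1}]\le(C/L+C_Lr)[\cO_k]\le\frac12[\cO_k]$. Hence, with a constant $C_\cO$ depending on the loops,
\begin{equation}\label{e:obs}
[\cO_k]\le C_\cO2^{-k},\qquad|\cO_{k+1}(0)-\cO_k(0)|\le C_\cO2^{-k}.
\end{equation}

\section{Convergence of the Construction}\label{s:limit}

\begin{ppn}\label{p:limit}
On the disc of those $g$ for which $k$ is allowed, $\cO_k(0)$ converges as $N\to\infty$ to a holomorphic function $w_k(\ell_1,\dots,\ell_j;g)$. Moreover $w_k(\ell_1,\dots,\ell_j;g)=\prod_iw_k(\ell_i;g)$.
\end{ppn}

\begin{proof}
We use approximation by trace polynomials, as in \cite{Jek}. A trace polynomial is a finite linear combination, with coefficients independent of $N$, of words in matrix variables multiplied by normalized traces of words. Consider a sequence $\Phi_N$ of matrix or scalar valued functions of countably many variables, each ranging over a ball in $\g_\C$. Call it \emph{tame} if for each $\delta>0$ there is a trace polynomial $f$ with $\limsup_N\sup\|\Phi_N-f\|\le\delta$. Trace polynomials are Lipschitz on bounded sets, uniformly in $N$. So tameness is preserved by sums, products, compositions, and limits which are uniform in $N$.

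It is also preserved by expectation over the noise. For a trace polynomial, removing the truncation changes the expectation by $o(1)$. For the Gaussian matrices we apply Wick's formula and contract one pair at a time, using
\[
\E\,SYS=-\tfrac12\tr Y+\tfrac1{2N}Y^T,\qquad\E\,\tr(SY)\,S=-N^{-2}\pi(Y).
\]
The transpose of a word in antisymmetric matrices is a word, up to sign. So the result is a trace polynomial whose coefficients are polynomials in $1/N$. A contraction between different traces costs $N^{-2}$. Hence, for tame scalar functions,
\begin{equation}\label{e:fact}
\E(\Phi\Phi')-\E\Phi\,\E\Phi'\to0\quad\text{uniformly in the remaining variables.}
\end{equation}

Fix $g$. We show by induction that $g_k$ converges, and that $\cO_k$ and the components of $F_k$ are tame. This is clear for $k=0$. The kernels of $H$ and of the solution operator of \eqref{e:linsys} are summable and independent of $N$. The Picard iterates of Lemma \ref{l:dyn} are uniformly Lipschitz in time on each period, so their time integrals are uniform limits of Riemann sums. Thus the components of each iterate are tame functions of $(B,S)$. The same follows for $X^*$, and then for $\tilde F$ and $\cO_{k+1}$.

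By Cauchy's formula, each entry of the scalar kernel of $\D\tilde F(0)$ converges. The number $z_k$ is determined by moments of this kernel of order at most two, and the fourth moment is bounded. So $z_k$ converges, and the induction is complete.

In particular $\cO_k(0)$ converges. It is bounded by \eqref{e:obs}, so the limit is holomorphic by Vitali's theorem. Finally, \eqref{e:fact} shows by induction on $k$ that the function $\cO_k$ for several loops differs by a uniform $o(1)$ from the product of those for the single loops.
\end{proof}

\section{Comparison with the Gibbs Measure}\label{s:comp}

In this section and the next, $g=1/\beta>0$ and all levels considered are allowed. We begin with a consequence of Gaussian domination \cite{FSS}.

\begin{lem}\label{l:gd}
Under \eqref{e:gibbs}, $\|U_p-1\|\le8\beta^{-1/2}$ with probability at least $1-e^{-N}$. The same bound holds for a single matrix in $SO(N)$ with density proportional to $e^{N\beta\Tr U}$.
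\end{lem}

\begin{proof}
Cut the torus into two equal halves by two hyperplanes which bisect edges, one of them bisecting $p$. The bisected edges form a forest, so by gauge invariance we may set their matrices to the identity. Let $Y$ be the vector of matrices in the two boundary layers of one half, and $Y'$ the mirror image vector in the other half. Then $\|U_p-1\|=\|Y_e-Y'_e\|$ for some $e$. The law of $(Y,Y')$ is proportional to $e^{-N\beta\|Y-Y'\|_2^2/2}\nu(dY)\nu(dY')$ for a finite measure $\nu$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The single matrix has the same description, with $\nu$ the Haar measure.

The function $y\mapsto\iint e^{-N\beta\|Y-Y'-y\|_2^2/2}\,d\nu\,d\nu$ has a nonnegative Fourier transform, so it is maximal at $y=0$. That is, $\E e^{N\beta(y,Y-Y')}\le e^{N\beta\|y\|_2^2/2}$. For unit vectors $v,v'$, the probability that $v^T(Y_e-Y'_e)v'\ge4\beta^{-1/2}$ is therefore at most $e^{-8N}$. A union bound over pairs from a $\frac14$-net of the sphere with at most $9^N$ points completes the proof.
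\end{proof}

\subsection{The block fields}
Let $U^{(0)}$ be a sample of \eqref{e:gibbs}, extended periodically to $\Z^d$. Define
\[
U^{(k+1)}_b=Z_b\,Q_b(U^{(k)}),
\]
where the $Z_b$ are new independent matrices with density proportional to $\exp(Nag_k^{-1}\Tr Z)$. This law is invariant under conjugation and inversion, so the orientation of $b$ is immaterial. The law of each $U^{(k)}$ is invariant under the symmetries of $\Z^d$. Put
\[
\eps_k=\Lambda\,\bar g_k^{1/2}.
\]
We call the level $k$ \emph{flat} if $\|U^{(k)}_p-1\|\le\eps_k$ w.h.p.\ for each plaquette $p$. By Lemma \ref{l:gd} and \eqref{e:flow}, level $0$ is flat, and $\|Z_b-1\|\le12\bar g_k^{1/2}\le\eps_k$ w.h.p.

To speak of densities we keep finitely many variables: all edges of the torus on level $0$, and the edges of the box $\{|y|\le M(2L)^{-k}/4\}$ on level $k\ge1$. For any fixed number of levels and large $N$, these form a Markov chain. Conditioning on $U^{(k)}$ refers to these variables. Let $p_k$ be their density, and define the \emph{true force}
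\[
\xi^{(k)}=-\frac{g_k}N\nabla\log p_k .
\]
Thus $\xi^{(0)}$ is Wilson's force. The pair $(U,V)=(U^{(k)},U^{(k+1)})$ has density proportional to $p_k(U)e^{-NaJ(U,V)/g_k}$. Hence
\[
(1+z_k)\,\xi_b^{(k+1)}=\E[\nabla_b^VJ\mid V]=\E[\pi(Z_b)\mid V].
\]
It follows that on every level
\begin{equation}\label{e:xi}
\|\xi_e^{(k)}\|\le2d\quad\text{always},\qquad\|\xi_e^{(k)}\|\le C\bar g_k^{1/2}\quad\text{w.h.p.}
\end{equation}

Let $G^{\rm true}=\xi^{(k)}+a\nabla^UJ$, and let $\Psi^{\rm true}$ be given by \eqref{e:Psidef} with $G^{\rm true}$ in place of $G$. For $Y\in\g$, consider the vector field $T_{be}^{-1}YT_{be}U_e$ in the variable $U_e$. Either $T_{be}$ does not involve $U_e$, or it involves it only through a last factor $U_e^{-1}$. So the vector field is right or left invariant, and it preserves Haar measure. Integration by parts gives $\E[T_{be}G_e^{\rm true}T_{be}^{-1}\mid V]=0$. Therefore
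\begin{equation}\label{e:true}
(1+z_k)\,\xi^{(k+1)}=\E[\Psi^{\rm true}\mid V].
\end{equation}

\subsection{The comparison}
A \emph{chart} of radius $m$ at a point for $U^{(k)}$ is a pair $(h,A)$, where $h$ is an $SO(N)$-valued gauge transformation, $A$ is a real field with $\|A\|\le\rho/2$, and $(U^{(k)})^h=e^A$ on the edges within distance $m$ of that point. For an edge $e$ starting at $x$, put
\[
\err_k(e,m)=\sup\big\|h_x\xi^{(k)}_eh_x^{-1}-F_k(A)_e\big\|,\qquad
\err'_k(m)=\sup\Big|\E\Big[\prod_i\tr U^{(0)}_{\ell_i}\,\Big|\,U^{(k)}\Big]-\cO_k(A)\Big|.
\]
The suprema are over all charts of radius $m$, at $e$ and at the origin respectively. They are zero if there is no such chart.

\begin{ppn}\label{p:comp}
There is $m_0=m_0(L,\eta)$ with the following property. If the levels below $k$ are flat, then for each fixed $e$ and $m\ge m_0$, w.h.p.
\[
\err_k(e,m)\le m^{-4},\qquad\err'_k(m)\le C'_\cO2^{-k}m^{-4}.
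\]
\end{ppn}

\begin{proof}
For $k=0$ the first error vanishes. The second is bounded, and it vanishes once the chart contains the loops. Assume the statement for $k$, and assume that level $k$ is flat. Write $(U,V)=(U^{(k)},U^{(k+1)})$ and $\eps=\eps_k$. Condition on $V$, and let $(h,B)$ be any chart of radius $m$ for $V$, at a coarse edge $b$ or at the origin. Let $o$ be the position of its centre in the fine lattice. All balls below are centred at $o$. Extend $h$ to the fine lattice so that $U^h=e^{HB}$ on the forest.

\textbf{Step 1: a chart for $U$.} Suppose that
\begin{equation}\label{e:good}
\|U_p-1\|\le2\eps,\qquad\|V_{b'}Q_{b'}(U)^{-1}-1\|\le2\eps\qquad\text{for all }p,b'\text{ in the ball of radius }2Lm.
\end{equation}
By \eqref{e:Q}, the plaquette variables of $V$ in the chart are within $C_L\eps$ of the identity. Closing each free edge to a short loop as in the proof of \eqref{e:forest}, we see that $U^h=e^A$ with $\|A_e\|\le C_L\rho$ on the ball of radius $\frac78Lm$. Away from the boundaries of these regions, $\dd A$, $\dd B$ and $qA-B$ are therefore bounded by $C_L(\eps+\rho^2)$.

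The field $X=A-HB$ vanishes on the forest, and
\[
\dd X=\dd A-\dd HB,\qquad qX=qA-B+K_{k+1}B.
\]
The operators $\dd H$ and $K_{k+1}$ have rapidly decaying kernels and annihilate gradients. To evaluate them at a point $x$, we may thus subtract from $B$ the gradient which puts it in an axial gauge centred near $x$. In that gauge, its value at $s$ coarse steps from $x$ is a sum of at most $C(1+s)$ values of $\dd B$, taken within $C(1+s)$ steps of $x$. So $\dd HB$ and $K_{k+1}B$ are bounded at $x$ by $C_L\|\dd B\|_{x,L}$. Now \eqref{e:forest} gives, on the ball of radius $\frac34Lm$,
\[
\|X_e\|\le C_L(\eps+\rho^2+\rho m^{-4})\le\rho/8.
\]
Set $X=0$ outside this ball, and $A=HB+X$ everywhere. We call the ball of radius $Lm/2$ the inner ball. Then $(h,A)$ is a chart of radius $Lm/4\ge m_0$ for $U$ at every point of the inner ball.

\textbf{Step 2: the true dynamics.} Fix a large $T\in\tau\mathbb N$. Run \eqref{e:dyn} during $[-T,0]$ on the free edges of the inner ball, starting from $U$, with the force $G^{\rm true}$, with $t^2=g_k$, and with untruncated Gaussian noise. Keep all other edges and $V$ fixed. The flow preserves energy and phase space volume, and the momenta are resampled from their equilibrium law. So the law of $(U,V)$ is the same at all times.

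W.h.p.\ the finitely many noise matrices have norm at most $3$. The velocities are then bounded uniformly in $N$, by \eqref{e:xi}. Applying flatness and Lemma \ref{l:gd} on a fine grid of times shows that w.h.p.\ \eqref{e:good} holds throughout $[-T,0]$. At each fixed time, w.h.p., all edges $e$ of the inner ball satisfy
\begin{equation}\label{e:goodtime}
\err_k(e,Lm/4)\le(Lm/4)^{-4},\qquad\|G^{\rm true}_e\|\le C_L\eps .
\end{equation}
By Fubini's theorem, the set of times at which \eqref{e:goodtime} fails has measure tending to zero in probability. In particular, w.h.p.\ $\|P\|\le C_L\eps\le\rho/4$ throughout. None of these events depends on the chart.

\textbf{Step 3: coupling.} The transformation $h$ does not change in time, since the forest is frozen. It is independent of the noise, so the noise conjugated by $h$ has the original law. Truncate this conjugated noise, complete it by independent noise for the other edges and for earlier times, and let $X^*$ be given by Lemma \ref{l:dyn}.

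In the gauge $h$, the true pair $(X,P)$ solves the equations of that lemma with two changes. In the inner ball, $\dot P$ has an additional term bounded by $\err_k(e,Lm/4)$. Outside the inner ball, $P$ is zero, which amounts to changing $\dot P$ and the resets by at most $C_L$. In the norm $\|\cdot\|_{o,L}$ these changes are at most $C_Lm^{-4}$, except on a set of times of measure $o(1)$, on which they are bounded. Apply \eqref{e:duh} to the difference of the two solutions. The nonlinear terms have Lipschitz constant $Cr$ and are absorbed by Gronwall's inequality. For $T$ large in terms of $m$ and $L$, we obtain w.h.p.
\begin{equation}\label{e:couple}
\|X(0)-X^*\|_{o,L}\le C_Lm^{-4}.
\end{equation}

\textbf{Step 4: conclusion.} Take $m_0\ge2m_1$, so that the sum in \eqref{e:Psidef} stays in the inner ball. By \eqref{e:goodtime} at time zero, \eqref{e:PsiX} and \eqref{e:couple}, the matrix $\Psi_b^{\rm true}$ in the gauge $h$ differs w.h.p.\ from $\Psi(X^*,B)_b$ by at most
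\[
CL^3(Lm/4)^{-4}+C_L\eta\,m^{-4}\le\tfrac14m^{-4}.
\]
Both matrices are bounded uniformly in $N$. The exceptional event does not depend on the chart, and its conditional probability given $V$ tends to zero in probability. Take conditional expectations and use \eqref{e:true}. Then w.h.p., simultaneously for all charts, $(1+z_k)\xi_b^{(k+1)}$ in the gauge $h$ is within $\frac12m^{-4}$ of $\E\Psi(X^*,B)_b$. The density $p_{k+1}$ is invariant under the symmetries fixing the origin, so the same holds for each term of the average defining $\tilde F$. Dividing by $1+z_k$ proves the first bound.

For the second bound, use the Markov property, the induction hypothesis at time zero, \eqref{e:obs} and \eqref{e:couple}. They give, w.h.p.,
\[
\err'_{k+1}(m)\le C'_\cO2^{-k}(Lm/4)^{-4}+C_LC_\cO2^{-k}m^{-4}.
\]
This is at most $C'_\cO2^{-k-1}m^{-4}$ if $C'_\cO$ is large enough.
\end{proof}

\section{Three Half-spaces}\label{s:three}

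\begin{ppn}\label{p:flat}
Every allowed level is flat.
\end{ppn}

We argue by induction. For the rest of this section the levels $0,\dots,k$ are flat and $k+1$ is allowed. Write $\eps=\eps_k$ and $V=U^{(k+1)}$. By \eqref{e:Q}, each plaquette variable of $V$ is w.h.p.\ within $C_L\eps$ of the identity. We have to remove the factor $C_L$.

Let $p$ be the plaquette which starts at $4e_1$ and makes the steps $e_1,e_2,-e_1,-e_2$. Let $\bar p$ be its mirror image in the hyperplane $x_1=0$. Let $\Gamma$ be the holonomy of $V$ along the straight line from $4e_1$ to $-4e_1$.

\begin{lem}\label{l:odd}
W.h.p.\ $\|\pi(V_p)+\Gamma\pi(V_{\bar p})\Gamma^{-1}\|\le\eps/20$.
\end{lem}

\begin{proof}
The quantity is gauge invariant. Put $m=\eps^{-1/3}$. In an axial gauge, w.h.p., $V=e^B$ on the ball of radius $3m$ about the origin, with $\|B\|\le C_L\eps^{2/3}$. Set $B=0$ elsewhere. This is a chart of radius $m$ at each point of the ball of radius $m$. On that ball, $\|\dd B\|\le C_L\eps$. By \eqref{e:flow} and Cauchy's estimate,
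\[
\|F_{k+1}(B)-K_{k+1}B\|\le C_\rho(\eps^2\|B\|+\|B\|^2)\le C_\rho\eps^{4/3}.
\]
So Proposition \ref{p:comp} and \eqref{e:xi} give $\|K_{k+1}B\|\le C\eps/\Lambda+C_\rho\eps^{4/3}$ on the same ball, w.h.p.

The plaquette $\bar p$ is a translate of $p$ with the opposite orientation. We apply Lemma \ref{l:lin}(iii), noting that the region outside the ball contributes at most $C(n/m)^4\|B\|$ to the weighted norms. This gives
\[
\|(\dd B)_p+(\dd B)_{\bar p}\|\le\big(C_Ln^{-1}+C_n\Lambda^{-1}+C_nC_\rho\eps^{1/3}\big)\eps .
\]
The matrix in the statement differs from $(\dd B)_p+(\dd B)_{\bar p}$ by at most $C\|B\|^2\le C_L\eps^{4/3}$. Choose $n$ large in terms of $L$, then $\Lambda$ large, and then $c_0$ small, recalling that $\eps\le\Lambda c_0^{1/2}$.
\end{proof}

\subsection{The gluing}
Given the matrices in the hyperplanes $x_1=0$ and $x_1=M/2$, the two halves of the torus are independent, and their laws are mirror images of each other. Sample the hyperplanes, and then three conditionally independent copies of one half, which we call \emph{pages} $1,2,3$. For each pair $(i,i')\in\{(1,2),(2,3),(3,1)\}$, put page $i$ on the side $x_1>0$ and the mirror image of page $i'$ on the other side. Each pair is a sample of \eqref{e:gibbs}. We call $|x_1|$ the depth, on every level. Only bounded regions matter below, and $M$ is large.

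We construct block fields for all three pairs, coupling the matrices $Z_b$ on each level as follows.
\begin{itemize}
\item An edge of page $i$ with both ends at depth at least $4$ receives the same matrix in the two pairs containing that page.
\item Consider a line normal to the hyperplane, and its four edges in page $i$ leading from depth $4$ to depth $0$. Let $Q_1,\dots,Q_4$ be their block averages in a given pair. Take independent samples $Z_1,\dots,Z_4$, common to the two pairs, and give the $s$-th edge the matrix $(Q_1\cdots Q_{s-1})^{-1}Z_s(Q_1\cdots Q_{s-1})$. The holonomy along these four edges is then $Z_1\cdots Z_4\,Q_1\cdots Q_4$.
\item All other matrices are independent.
\end{itemize}
By conjugation invariance, the block fields of each pair have the correct joint law. Since $|u|<3L$, an edge at depth at least $4$ depends only on edges at depth at least $4$ on the previous level. So at depth at least $4$, the block fields of a page agree in its two pairs.

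For a site $y$ of the hyperplane on level $j$, let $\Gamma_{ii'}$ be the holonomy in the pair $(i,i')$ along the normal line through $y$, from depth $4$ in page $i$ to depth $4$ in page $i'$. Put
\[
\Theta_j(y)=\Gamma_{12}\Gamma_{23}\Gamma_{31}.
\]

\begin{lem}\label{l:tri}
For $j\le k+1$ and each $y$, w.h.p.\ $\|\Theta_j(y)-1\|\le C_L\sum_{i<j}\eps_i^2$.
\end{lem}

\begin{proof}
On level $0$ every edge is traversed once in each direction, so $\Theta_0=1$. Let $j\le k$. By the second rule of the coupling, $\Theta_{j+1}(y)$ is conjugate to the product $\Theta^Q$ of the $24$ block averages along the three lines.

We use the following observation. Suppose that orthogonal matrices $Y_s$ depending on $\sigma$, and fixed orthogonal matrices $Q_s$, satisfy $\|Y_s-Q_s\|\le\delta$ and $\|\mathbf EY_s-Q_s\|\le\delta^2$ for $s\le25$. Expanding the product gives
\begin{equation}\label{e:prod}
\Big\|\mathbf E\prod_sY_s-\prod_sQ_s\Big\|\le C\delta^2.
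\end{equation}
Replace each of the $24$ block averages by the level $j$ holonomy along its random path $\gamma$. For the eight edges of one pair we use the same connecting path, so that the intermediate connecting paths cancel. We use $\sigma$ for the pairs $(1,2)$ and $(3,1)$, and its mirror image $\bar\sigma$ for the pair $(2,3)$. The two have the same law. The connecting paths now also cancel in pages $2$ and $3$.

In the coordinates of page $1$, the product starts along $\sigma$ and returns along $\bar\sigma$. Let $Y_{25}$ be the holonomy in page $1$ of the loop which leaves along $\bar\sigma$, moves in the normal direction, and returns along $\sigma$. Put $Q_{25}=1$. Exchanging $\sigma$ and $\bar\sigma$ inverts $Y_{25}$, so $\mathbf E\pi(Y_{25})=0$. By this, \eqref{e:Q} and the flatness of level $j$, the hypotheses of \eqref{e:prod} hold w.h.p.\ with $\delta=C_L\eps_j$.

For each $\sigma$, the product $\prod_sY_s$ is conjugate to $\Theta_j(y')$, where $y'$ is the projection of $Ly+u$ to the hyperplane. Hence
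\[
\|\Theta_{j+1}(y)-1\|=\|\Theta^Q-1\|\le\max_{y'}\|\Theta_j(y')-1\|+C_L\eps_j^2 ,
\]
and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flat}]
Let $Y_i$ be the matrix $\pi(V_p)$ in page $i$. Lemma \ref{l:odd} applies to each pair, so w.h.p.\ $\|Y_i+\Gamma_{ii'}Y_{i'}\Gamma_{ii'}^{-1}\|\le\eps/20$ for all three. Combining these bounds gives, with $\Theta=\Theta_{k+1}(0)$,
\[
\|Y_1+\Theta Y_1\Theta^{-1}\|\le3\eps/20.
\]
By Lemma \ref{l:tri}, $\|\Theta-1\|\le C_L\Lambda^2c_0\le1/2$ w.h.p. The left side is then at least $\|Y_1\|$. Since $V_p$ is already known to be close to the identity, $\|V_p-1\|\le2\|Y_1\|\le\eps/2\le\eps_{k+1}$ w.h.p. By lattice symmetry this holds for every plaquette.
\end{proof}

\section{Proofs of the Main Results}\label{s:proofs}

Let $k$ be allowed for $g=1/\beta$. By Proposition \ref{p:flat}, an axial gauge w.h.p.\ provides a chart of radius $m_0$ for $U^{(k)}$ at the origin. Proposition \ref{p:comp} and \eqref{e:obs} show that the conditional expectation of $\prod_i\tr U^{(0)}_{\ell_i}$ given $U^{(k)}$ is w.h.p.\ within $C''_\cO2^{-k}$ of $\cO_k(0)$. Taking expectations and using Proposition \ref{p:limit},
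\begin{equation}\label{e:final}
\limsup_{N\to\infty}\Big|\frac{\langle W_{\ell_1}\cdots W_{\ell_j}\rangle_{N,\beta}}{N^j}-\prod_{i=1}^jw_k(\ell_i;1/\beta)\Big|\le C''_\cO2^{-k}.
\end{equation}
The functions $w_k$ were constructed without reference to $M_N$, and they are real for $g>0$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $\beta_0=2/c_0$. All levels are allowed for $|g|<1/\beta_0$. By \eqref{e:obs}, the functions $w_k(\ell;\cdot)$ converge uniformly on this disc to a bounded holomorphic function. Let $b_n(\ell)$ be its Taylor coefficients, and let $k\to\infty$ in \eqref{e:final}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Apply Theorem \ref{t:main} to one and to two copies of the loop $\ell^n$. This shows that $\tr U_\ell^n$ converges in $L^2$ to a constant for every $n$, which gives the first claim. The derivative of $N^{-2}M^{-d}\log Z_{M,N,\beta}$ in $\beta$ is $\binom d2\langle W_p\rangle_{N,\beta}/N$. The second claim follows by dominated convergence.
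\end{proof}

\begin{proof}[Proof of Theorem \ref{t:four}]
Put $v_k=w_k(\ell;\cdot)-w_{k-1}(\ell;\cdot)$, with $w_{-1}=0$. This function is holomorphic and bounded by $C_\ell2^{-k}$ on the disc $|g|<c_0/(k+1)$. Let $b_n(\ell)$ be the sum over $k$ of its $n$-th Taylor coefficient. Cauchy's estimate and the inequality $\sum_k2^{-k}(k+1)^n\le C^{n+1}n!$ give the bound on $b_n(\ell)$.

Let $\beta>2/c_0$ and $x_k=2(k+1)/(c_0\beta)$, and let $k_*$ be the largest $k$ with $x_k\le1$. For $k\le k_*$, the value $v_k(1/\beta)$ differs from that of the Taylor polynomial of degree $n-1$ by at most $2C_\ell2^{-k}x_k^n$. For $k>k_*$, the value of the Taylor polynomial itself is at most $2C_\ell2^{-k}x_k^n$. Finally, apply \eqref{e:final} with $k=k_*$, and note that $2^{-k_*}\le2^{-k_*}x_{k_*+1}^n$. The total error is at most
\[
C'_\ell\sum_k2^{-k}x_k^n\le C''_\ell\,C^nn!\,\beta^{-n}.
\]
The last assertion follows from $n!\le n^n$, after increasing $\beta_0$.
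\end{proof}

\section{Concluding Remarks and Open questions}\label{s:open}

For $d\ge5$ the master field is now given by convergent series at both ends of the coupling range, by \cite{Cha19} and Theorem \ref{t:main}. Existence of the limit at intermediate couplings remains open. Our value of $\beta_0$ is far too large to say anything about where the two regimes meet.

For $d=4$, the induction stops at length $e^{c\beta}$, where \eqref{e:flow} no longer keeps the effective coupling small. Asymptotic freedom predicts that the coupling does become large at a length of this form. It also suggests that the factorial in Theorem \ref{t:four} cannot be removed. We have proved only the upper bounds. Can the sign of $z_k$ be determined within this scheme?

Periodic boundary conditions enter through Lemma \ref{l:gd} and the gluing of Section \ref{s:three}. It would be interesting to know whether the free boundary conditions of \cite{Cha19,BG} give the same limit. For $U(N)$ and $SU(N)$, the trace part of a small field would have to be followed separately in Lemma \ref{l:ward}, and we have not done this.

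Finally, the coefficients $b_n(\ell)$ are produced here by an iteration, and we have not matched them term by term with Feynman diagrams in a particular gauge. The strong coupling coefficients are sums over string trajectories. Is there a geometric description of the $b_n(\ell)$ of the same kind?

\end{document}
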